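\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1} (#2).}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Focal lines in the Oseen--Frank model]{Emergence of focal lines in the
Oseen--Frank model with large twist and bend constants}
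\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Oseen--Frank energy when the twist and bend
constants $k_2,k_3$ diverge, as they do at the transition to the smectic-A
phase. We prove that director fields with energy of order $\sqrt{k_1k_3}$ are
strongly compact, and that their limits are curl-free and have no walls. A focal
line, which the director meets at an angle $\theta$, costs at least
$\pi\sqrt{k_1k_3}\,(\theta-\sin\theta\cos\theta)$ per unit length. This bound
is the $\Gamma$-limit on a class of textures that contains the classical focal
conic domains. For prolate droplets with normal anchoring we find the minimal
energy to leading order and the limit of the minimizers, without assuming any
symmetry of the director. The main tool is a family of second-order entropies
for the eikonal equation in three dimensions.

\smallskip\noindent
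{\bf Keywords:} $\Gamma$-convergence; Oseen--Frank energy; Focal conics;
Eikonal equation; Entropies.

\smallskip\noindent
{\bf MSC:} 49J45 (82D30; 35F21).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded, smooth domain. For $0<\eps<1$ and
$u\in H^1(\Omega;\S^2)$ we define
\begin{equation}\label{eq:energy}
F_\eps(u):=\frac12\int_\Omega\Big(\eps|A(u)|^2+\frac1\eps|u\times\curl u|^2
+\beta_\eps(u\cdot\curl u)^2\Big)\d x .
\end{equation}
Here $A(u):=\nabla u\,(I-u\otimes u)$ collects the derivatives in the
directions orthogonal to $u$, and the parameter $\beta_\eps>0$ satisfies
\begin{equation}\label{eq:beta}
\beta_\eps\to+\infty,\qquad \eps\log\beta_\eps\to0\qquad\text{as }\eps\to0 .
\end{equation}
The functional $F_\eps$ is the Oseen--Frank energy divided by $\sqrt{k_1k_3}$,
with $\eps=\sqrt{k_1/k_3}$. The limit $\eps\to0$ describes a nematic that
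approaches the smectic-A phase (see Section~\ref{sec:model}).

Heuristically, a bound on $F_\eps$ forces $\curl u\approx0$. In the limit, $u$
should then be the gradient of a solution of the eikonal equation, whose level
sets form a stack of equidistant layers. Curved layers focus. The characteristic
defects of smectics are \emph{focal lines}, typically an ellipse and a confocal
hyperbola~\cite{Friedel,KL}. Near such a line the director resembles a
\emph{conical field}
\begin{equation}\label{eq:cone}
u_0=\cos\theta\,\tau+\sigma\sin\theta\,e,\qquad
\tau\in\S^2,\quad 0<\theta\le\frac\pi2,\quad\sigma=\pm1,
\end{equation}
where $e(x)$ is the unit radial vector about the axis $\R\tau$. This field is
not in $H^1$. It carries no topological charge, and it can be regularized by
tilting it towards $\tau$. However, tilting is a bend deformation, so it must
be spread over about $1/\eps$ dyadic scales. Optimizing the profile gives the
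line tension
\begin{equation}\label{eq:gamma}
\gamma(\theta):=2\pi\int_0^\theta\sin^2\psi\d\psi
=\pi(\theta-\sin\theta\cos\theta).
\end{equation}

The aim of this paper is to justify this picture for arbitrary director fields.
There are two difficulties. The energy does not give a uniform bound on the
gradient, so compactness is not clear. Moreover, the core of a defect spans
exponentially many scales, and there is no degree to prevent a cheaper
microstructure from forming there.

We call $x\in\Omega$ a \emph{conical point} of $u\colon\Omega\to\S^2$ if
$u(x+r\,\cdot)$ converges in $L^1(B_1)$, as $r\to0$, to a field of the
form~\eqref{eq:cone}. The set $S_u$ of conical points and the angle
$\theta\colon S_u\to(0,\pi/2]$ are Borel, and we put
\[
F_0(u):=\int_{S_u}\gamma(\theta)\d\H^1 .
\]
We write $J_u$ for the set of approximate jump points of $u$. By a \emph{focal
texture} we mean a curl-free field that is smooth outside finitely many arcs and
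points, and conical along the arcs (see Definition~\ref{def:texture}).

\begin{theorem}\label{th:Gamma}
Assume~\eqref{eq:beta}. The following statements hold along any sequence
$\eps\to0$.
\begin{enumerate}[label=(\roman*)]
\item If $\sup_\eps F_\eps(u_\eps)<+\infty$, then a subsequence converges in
$L^2(\Omega)$ to a field $u\colon\Omega\to\S^2$ with $\curl u=0$ and
$\H^1(J_u)=0$.
\item If $u_\eps\to u$ in $L^2(\Omega)$, then
$\liminf_{\eps\to0}F_\eps(u_\eps)\ge F_0(u)$.
\item If $u$ is a focal texture, there exist $u_\eps\in H^1(\Omega;\S^2)$ such
that $u_\eps\to u$ in $L^2(\Omega)$ and $F_\eps(u_\eps)\to F_0(u)$. If $u$ has
no singularities on $\partial\Omega$, then $u_\eps=u$ near $\partial\Omega$
for small $\eps$.
\end{enumerate}
\end{theorem}

Our second result concerns minimizers in a droplet with normal anchoring. Let
$\Omega$ be convex, with positive Gauss curvature, outer normal $\nu$ and
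support function $p(\omega):=\sup_{x\in\Omega}x\cdot\omega$, $\omega\in\S^2$. Set
\[
\mathcal A_\nu:=\{u\in H^1(\Omega;\S^2)\colon u=\nu\text{ on }\partial\Omega\}.
\]

\begin{theorem}\label{th:min}
Assume~\eqref{eq:beta}, and let $u_\eps^*$ minimize $F_\eps$ in $\mathcal A_\nu$.
\begin{enumerate}[label=(\roman*)]
\item For every $\eps$,
\[
F_\eps(u^*_\eps)\ge\min_{x_0\in\R^3}\int_{\S^2}
\big|\nabla_\omega\big(p(\omega)-x_0\cdot\omega\big)\big|\d\omega .
\]
The right-hand side is positive unless $\Omega$ is a ball.
\item Suppose that $p(\omega)=Q(\omega_3)$, where $Q$ is real-analytic, convex
and not affine on $[-1,1]$. Then $\bar u:=-\nabla\dist(\cdot,\partial\Omega)$
is singular along a segment of the $x_3$-axis, $u^*_\eps\to\bar u$ in
$L^2(\Omega)$, and
\[
\lim_{\eps\to0}F_\eps(u_\eps^*)=F_0(\bar u)
=2\pi\int_{-1}^1|Q'(z)-Q'(0)|\sqrt{1-z^2}\d z .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Prolate spheroids]
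A prolate spheroid with semi-axes $a>b=b$ has $Q(z)=\sqrt{b^2+c^2z^2}$, where
$c^2=a^2-b^2$. Its minimal Oseen--Frank energy is therefore asymptotic to
\[
2\pi\sqrt{k_1k_3}\,\Big(\frac{a^2}{c}\arcsin\frac ca-b\Big).
\]
\end{remark}

\begin{remark}[On the scope of Theorem~\ref{th:Gamma}]
Statements (i) and (ii) assume nothing about the limit. Recovery sequences,
however, are constructed only for focal textures. We do \emph{not} prove that
the $\Gamma$-limit equals $F_0$ on all the fields that may arise in~(i).
\end{remark}

The divergence of $k_2$ and $k_3$ was predicted by de Gennes~\cite{deGennes}.
The corresponding limit of Oseen--Frank minimizers has been studied by Pan and
Qi~\cite{PanQi} and by Aramaki, Chinen and Kato~\cite{ACK}. When the boundary
datum has a curl-free extension in $H^1$, the energy remains of order $k_1$ and
one can use weak compactness in $H^1$. Focal lines lie outside that regime. In
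the physics literature their energy is computed on a prescribed texture, after
cutting out a core~\cite{Kleman,KL}. The escape of the director along the line
was found by Cladis and Kl\'eman~\cite{CK} and by Meyer~\cite{Meyer}, for
radially symmetric fields in a capillary. The value $\gamma(\pi/2)=\pi^2/2$
agrees with the large-$k_3$ limit of their formula. To our knowledge, neither
compactness nor a sharp lower bound for general three-dimensional fields was
known at this energy scale.

In the plane, compactness for energies that approximate the eikonal equation
rests on \emph{entropies}. These are maps $\Phi$ such that $\Div\Phi(u)=0$ for
all smooth solutions~\cite{ADM,JK,DKMO,JP}. The result closest to
Theorem~\ref{th:Gamma}(i) is that of Bronsard, Golovaty, Lamy and
Sternberg~\cite{BGLS}, on planar unit fields with disparate elastic constants.
The method does not carry over to three dimensions. There, an entropy is an
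infinitesimal bending of the sphere, and hence is trivial. Likewise, the kinetic
formulation of~\cite{BI,BP} admits point singularities but no lines. We use
instead matrix-valued maps such that $\Div\Div\Phi(u)=0$ for smooth solutions.
There is one for each function on $\S^2$, and its production is controlled by
$F_\eps$ with a sharp constant (Proposition~\ref{prop:entropy}).

The remaining ingredients are classical. Compactness follows the scheme of the
averaging lemmas~\cite{GLPS,JP}, and the lower bound uses the blow-up
method~\cite{FM}. For droplets we calibrate with null Lagrangians built on the
Jacobian, in the spirit of~\cite{BCL,Lin}. We then identify the limit by a
relative entropy argument, as in~\cite{Dafermos}.

Two questions are left open. One is the behavior of minimizers when the boundary
datum produces a curved focal line, or a wall as in an oblate spheroid. The
other is the case of bounded $\beta_\eps$, where twist may survive in the limit.

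\subsection{Notation}
We write $(\nabla u)_{ij}=\partial_ju_i$ and
$\bb(u):=(\nabla u)u=\curl u\times u$. Points of $\S^2$ are denoted by $\omega$
or $\eta$. The symbols $\nabla_\omega$, $\Div_\omega$ and $\Delta_\omega$ denote
the tangential operators on $\S^2$. For $v\in\R^3$ we put
$v^\perp:=v-(v\cdot\omega)\omega$, with $\omega=u(x)$ when a field $u$ is given.
Finally, $v\odot w:=\frac12(v\otimes w+w\otimes v)$, and $B_\delta(P)$ is the
$\delta$-neighborhood of a set $P$.

\section{Nematics close to the smectic phase: the Oseen--Frank energy}
\label{sec:model}

In the Oseen--Frank theory, a nematic is described by a unit vector field $u$
with energy density $W$ given by
\[
2W=k_1(\Div u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2
+k_{24}\big(\tr(\nabla u)^2-(\Div u)^2\big).
\]
The four terms are splay, twist, bend and saddle-splay. In the smectic-A phase
the director is normal to equidistant layers, which allows splay but neither
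twist nor bend. Short-range layering is already present above the transition,
and it makes $k_2$ and $k_3$ grow while $k_1$ stays finite~\cite{deGennes}.

The integral of the saddle-splay term depends only on the trace of
$u$~\cite{HKL}. Hence $k_{24}$ does not affect the minimizers of a Dirichlet
problem, and we take $k_{24}=k_1$. The identities
$|\nabla u|^2=\tr(\nabla u)^2+|\curl u|^2=|A(u)|^2+|\bb(u)|^2$ then give
\[
2W=k_1|A(u)|^2+k_3|\bb(u)|^2+(k_2-k_1)(u\cdot\curl u)^2 .
\]
Dividing by $\sqrt{k_1k_3}$ we obtain~\eqref{eq:energy}, with
\[
\eps=\sqrt{k_1/k_3},\qquad\beta_\eps=(k_2-k_1)/\sqrt{k_1k_3}.
\]
Condition~\eqref{eq:beta} holds if $k_2/k_3$ is fixed. More generally, it holds
if $k_2/k_1=(k_3/k_1)^\alpha$ for some $\alpha>1/2$.

\section{Preliminaries}

\subsection{Elementary bounds and existence of minimizers}
For any $u\in H^1(\Omega;\S^2)$ we have
\begin{equation}\label{eq:basic}
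\int_\Omega|A(u)|\,|\bb(u)|\d x\le F_\eps(u),\qquad
\int_\Omega|\curl u|^2\d x\le2(\eps+\beta_\eps^{-1})F_\eps(u).
\end{equation}
The energy density is a quadratic form in $\nabla u$, and it lies between
$\frac\eps2|\nabla u|^2$ and $N_\eps|\nabla u|^2$, where
\begin{equation}\label{eq:N}
N_\eps:=\eps^{-1}+\beta_\eps,\qquad\eps\log N_\eps\to0 .
\end{equation}
If $\Omega$ is convex, $\mathcal A_\nu$ contains the extension of $\nu$ that is
constant along the rays from an interior point. Minimizers thus exist by the
direct method (see~\cite{HKL}).

\subsection{The Jacobian vector field}
Following~\cite{BCL}, we associate with $u\in H^1(\Omega;\S^2)$ the field
\[
D(u):=(u\cdot\partial_2u\times\partial_3u,\ u\cdot\partial_3u\times\partial_1u,\
u\cdot\partial_1u\times\partial_2u)\in L^1(\Omega;\R^3).
\]
At a given point, rotate the coordinates so that $u=e_3$. Then
\begin{equation}\label{eq:block}
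\nabla u=\begin{pmatrix}A&\bb\\0&0\end{pmatrix},\qquad
D=\nabla u_1\times\nabla u_2,
\end{equation}
with $A\in\R^{2\times2}$ and $\bb\in\R^2$. Expanding the products, we find
\begin{equation}\label{eq:Dperp}
D^\perp=-\big((\tr A)I-A\big)\bb,\qquad(\nabla u)\curl u=D\times u .
\end{equation}

\begin{lemma}\label{lem:D}
Let $u\in H^1(\Omega;\S^2)$ and $q\in C^\infty(\S^2)$.
\begin{enumerate}[label=(\roman*)]
\item $\int_\Omega|D(u)^\perp|\d x\le\int_\Omega|A(u)||\bb(u)|\d x\le F_\eps(u)$.
\item $\big(u\times\nabla_\omega q(u)\big)\cdot D(u)=\Div\big(q(u)\curl u\big)$
in the sense of distributions.
\item Suppose that $u=\nu$ on $\partial\Omega$ and $\int_{\S^2}q=0$. Let $K$ be
the Gauss curvature of $\partial\Omega$. Then, for any
$\chi\in C^\infty(\overline\Omega)$,
\[
\int_\Omega q(u)\,\nabla\chi\cdot D(u)\d x
=\int_{\partial\Omega}\chi\,q(\nu)K\d\H^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
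Statements (i) and (ii) follow from~\eqref{eq:Dperp} and $\Div\curl u=0$. For
(iii), write $q$ times the area form of $\S^2$ as $\mathrm d\alpha$, and extend
$\alpha$ to a smooth, compactly supported $1$-form on $\R^3$. If
$v\colon\overline\Omega\to\R^3$ is smooth and equals $\nu$ on $\partial\Omega$,
Stokes' theorem gives
\[
\int_\Omega\mathrm d\chi\wedge v^*\mathrm d\alpha
=\int_{\partial\Omega}\chi\,\nu^*\mathrm d\alpha .
\]
We conclude by letting $v\to u$ in $H^1$.
\end{proof}

\subsection{Focal textures}
In a normal tube around a smooth arc $\Gamma$ we write $x=\Gamma(s)+re$. Here
$s$ is the arclength, $\tau=\Gamma'(s)$, and $e$ is a unit vector orthogonal
to $\tau$.

\begin{definition}\label{def:texture}
Let $u$ be a unit field on an open neighborhood $U$ of $\overline\Omega$. We
call $u$ a \emph{focal texture} if there are a finite set $P$ and finitely many
smooth, compact, embedded, oriented arcs with the following properties. The arcs
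meet $P$ exactly at their endpoints and are otherwise disjoint. Moreover, if
$\Sigma$ is the union of $P$ and the arcs, then:
\begin{enumerate}[label=(T\arabic*)]
\item $u$ is smooth and curl-free in $U\setminus\Sigma$, with
$|\nabla u|\le C/\dist(\cdot,\Sigma)$, and $\H^1(\Sigma\cap\partial\Omega)=0$.
\item Each arc carries a sign $\sigma$ and, away from its endpoints, a smooth
function $\theta(s)\in(0,\pi/2]$. There is $M\ge1$ such that, for all small
$\delta$, the normal tube of radius $\delta^M$ around
$\Sigma\setminus B_\delta(P)$ is embedded, and in its intersection with $U$
\[
u=\cos\theta\,\tau+\sigma\sin\theta\,e+w,\qquad
\frac{|w|}r+|\nabla w|+|\theta'|\le\delta^{-M}.
\]
\end{enumerate}
\end{definition}

For a focal texture, $S_u$ coincides with $\Sigma\cap\Omega$ up to a finite set.
The negative powers of $\delta$ allow the cones to close up at the points of $P$.

\begin{remark}[Focal conic domains]
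Suppose that $\theta$ is smooth and bounded away from zero along a compact arc,
and that $u$ is constant on the generators of the cones. This means that
$u(\Gamma(s)+\sigma t\omega)=\omega$ for
$\omega=\cos\theta\,\tau+\sigma\sin\theta\,e$ and small $t>0$. The map that
sends $(s,t,e)$ to the tubular coordinates of $\Gamma(s)+\sigma t\omega$ is
smooth up to $t=0$, and it is a local diffeomorphism there. Hence $u$ is smooth
in tubular coordinates up to $r=0$, so that $w=O(r)$ and $\nabla w=O(1)$.

This applies to the classical focal conic domains~\cite{KL}, for which
\[
u=\nabla\varphi,\qquad
\varphi(x)=\min_t\big(c\cos t+|x-(a\cos t,\,b\sin t,\,0)|\big),\qquad
c^2=a^2-b^2 .
\]
The singular lines are the ellipse, where $\cot\theta=(c/b)|\sin t|$, and the
branch of hyperbola $(c\cosh v,0,b\sinh v)$, where $\cot\theta=(a/b)|\sinh v|$.
For the toric domain, $a=b=R$, the circle contributes $\pi^3R$ to $F_0$ and the
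whole axis contributes $2\pi R$.
\end{remark}

\section{The $\Gamma$-convergence result}

\subsection{A preliminary computation: second-order entropies}
For $\lambda\in C^\infty(\S^2)$ we define
\begin{equation}\label{eq:Phi}
\Phi_\lambda(\omega):=\lambda I-\omega\odot\nabla_\omega\lambda
+\tfrac12(\Delta_\omega\lambda)\,\omega\otimes\omega,\qquad
g_\lambda:=\lambda+\tfrac12\Delta_\omega\lambda .
\end{equation}

\begin{prop}\label{prop:entropy}
There is a smooth map $R_\lambda\colon\S^2\to\R^{3\times3}$ such that every
$u\in H^1(\Omega;\S^2)$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:entropy}
\Div\Div\Phi_\lambda(u)=-\nabla_\omega g_\lambda(u)\cdot D(u)^\perp
+\Div\big(R_\lambda(u)\curl u\big).
\end{equation}
\end{prop}

\begin{proof}
Put $V:=\nabla_\omega\lambda$, $h:=\Delta_\omega\lambda$ and
$Z:=\frac12h\omega-V$. All of these are evaluated at $u$ below. The double
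divergence depends only on the symmetric part of a matrix, so the left-hand side
of~\eqref{eq:entropy} is $\Div Y$, where
\[
Y_i:=\partial_j\big(\lambda\delta_{ij}-V_iu_j+\tfrac12hu_iu_j\big).
\]
By the chain rule and the identity $(\nabla u)^TV=(\nabla u)V+V\times\curl u$,
\[
Y=(\Div u)Z-(\nabla u)Z+\Big[V\times\curl u-\mathrm dV(\bb)+h\bb
+\tfrac12(\nabla_\omega h\cdot\bb)u\Big].
\]
Since $\bb=\curl u\times u$, the bracket has the form $R_\lambda(u)\curl u$.

For any two vector fields $u,Z$ of class $H^1$ we have
\[
\Div\big((\Div u)Z-(\nabla u)Z\big)=\Div u\,\Div Z-\tr(\nabla Z\,\nabla u).
\]
Indeed, the second derivatives cancel for smooth fields, and the general case
follows by density. In the coordinates~\eqref{eq:block}, the Cayley--Hamilton
theorem for $A$ and~\eqref{eq:Dperp} give
\[
(\Div u)\nabla u-(\nabla u)^2=\begin{pmatrix}(\det A)I&-D^\perp\\0&0\end{pmatrix}.
\]
Since $\nabla Z=\mathrm dZ\circ\nabla u$, it follows that
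\[
\Div u\,\Div Z-\tr(\nabla Z\,\nabla u)
=\det A\,\Div_\omega Z-u\cdot\mathrm dZ(D^\perp).
\]
Now $\Div_\omega Z=h-\Delta_\omega\lambda=0$. Moreover, for a tangent vector $v$
we have $\omega\cdot\mathrm dV(v)=-V\cdot v$, and hence
\[
\omega\cdot\mathrm dZ(v)=\tfrac12\nabla_\omega h\cdot v+V\cdot v
=\nabla_\omega g_\lambda\cdot v .\qedhere
\]
\end{proof}

We will often take $\lambda(\omega)=\ell(\eta\cdot\omega)$, with $\eta\in\S^2$.
In this case $\eta\cdot\Phi_\lambda(\omega)\eta=(L\ell)(\eta\cdot\omega)$, where
\begin{equation}\label{eq:L}
L\ell:=\ell-z\ell'+\tfrac12z^2(1-z^2)\ell'' .
\end{equation}
For $\ell=zy(z)$, this factors as
\begin{equation}\label{eq:Lfactor}
L(zy)=\tfrac12z^3\big((1-z^2)y'\big)' .
\end{equation}

\subsection{Compactness}

\begin{theorem}\label{th:compact}
Any sequence $u_n\in H^1(\Omega;\S^2)$ such that
\[
\sup_n\int_\Omega\big(|\curl u_n|+|D(u_n)^\perp|\big)\d x<+\infty
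\]
is precompact in $L^2(\Omega;\R^3)$.
\end{theorem}

\begin{proof}
Fix $\chi\in C_c^\infty(\Omega)$. For $m\in C^\infty(\S^2\times\S^2)$, define
\[
T_n[m](\xi):=\int\chi(x)\,m\Big(\frac\xi{|\xi|},u_n(x)\Big)e^{-ix\cdot\xi}\d x .
\]
We call $m=m(\eta,\omega)$ \emph{tight} if
$\sup_n\|T_n[m]\|_{L^2(\{|\xi|>R\})}\to0$ as $R\to+\infty$. Tightness is
preserved by sums and by multiplication by smooth functions of $\eta$.

It suffices to show that $\eta\times\omega$ and $\eta\cdot\omega$ are tight.
Indeed, the Fourier transforms of $\chi u_n$ then have uniformly small tails in
$L^2$. Thus $\chi u_n$ is precompact for every $\chi$, and $|u_n|=1$ gives the
result.

\step{1}{$\eta\times\omega$ and $\eta\cdot\Phi_\lambda(\omega)\eta$ are tight}
The sequence $\curl(\chi u_n)$ is bounded in $L^1$. By~\eqref{eq:entropy},
\[
\Div\Div\big(\chi\Phi_\lambda(u_n)\big)=a_n+\Div b_n
\]
with $a_n,b_n$ bounded in $L^1(\R^3)$. For either choice of $m$, let $w_{n,j}$
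be the Littlewood--Paley piece, at frequency $2^j\ge1$, of the inverse Fourier
transform of $T_n[m]$. The preceding bounds give $\|w_{n,j}\|_{L^1}\le C2^{-j}$.
Since $u_n$ is bounded, we also have $\|w_{n,j}\|_{L^\infty}\le C$. Hence
$\|w_{n,j}\|_{L^2}^2\le C2^{-j}$, which proves the claim.

If $\ell$ is a polynomial, then $\ell(\eta\cdot\omega)$ is a finite sum of
products of functions of $\eta$ and functions of $\omega$. Therefore
$(L\ell)(\eta\cdot\omega)$ is tight.

\step{2}{an averaging estimate}
We claim that
\begin{equation}\label{eq:average}
\|T_n[m]\|_{L^2(\R^3)}\le C\sup_{\eta\in\S^2}\|m(\eta,\cdot)\|_{H^{5/4}(\S^2)} .
\end{equation}
Expand $m(\eta,\cdot)$ in an orthonormal basis of spherical harmonics $Y_k$,
with eigenvalues $\kappa_k$. By the Cauchy--Schwarz inequality,
\[
|T_n[m](\xi)|^2\le\sup_\eta\|m(\eta,\cdot)\|^2_{H^{5/4}}
\sum_k(1+\kappa_k)^{-5/4}\big|\widehat{\chi Y_k(u_n)}(\xi)\big|^2 .
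\]
We integrate in $\xi$ and apply Plancherel's theorem. By the addition formula,
\[
\sum_k(1+\kappa_k)^{-5/4}\,Y_k(\omega)^2
=\frac1{4\pi}\sum_{l\ge0}\frac{2l+1}{(1+l(l+1))^{5/4}}<+\infty,
\]
and~\eqref{eq:average} follows.

\step{3}{$\eta\cdot\omega$ is tight}
Let $\vartheta$ be smooth and even, equal to $0$ on $[-\frac12,\frac12]$ and to
$1$ outside $[-1,1]$. For $0<\delta<1$, choose $y\in C^\infty([-1,1])$ with
\[
y'(z)=-\frac{2\,\vartheta(z/\delta)}{z(1+|z|)} .
\]
By~\eqref{eq:Lfactor},
\[
\varrho(z):=z-L(zy)=z\big(1-\vartheta(z/\delta)\big)
+\delta^{-1}z^2(1-|z|)\,\vartheta'(z/\delta).
\]
This function is supported in $[-\delta,\delta]$, and
$|\varrho^{(k)}|\le C\delta^{1-k}$ for $k\le2$. Thus $\varrho(\eta\cdot\omega)$
has norm $O(\delta^{1/2})$ in $H^1(\S^2)$ and $O(\delta^{-1/2})$ in $H^2(\S^2)$.
By interpolation, its norm in $H^{5/4}$ is $O(\delta^{1/4})$.

Approximating $zy$ in $C^4$, we find a polynomial $\ell$ such that
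$\eta\cdot\omega-(L\ell)(\eta\cdot\omega)$ has norm at most $C\delta^{1/4}$ in
$H^{5/4}$, for all $\eta$. As $\delta$ is arbitrary, Step~1
and~\eqref{eq:average} conclude the proof.
\end{proof}

\subsection{Core energy}
The next two lemmas produce the function $\gamma$, first as an entropy
production and then as the energy of a core.

Fix smooth, even functions $G_j$ on $[-1,1]$ such that
\begin{equation}\label{eq:G}
\sqrt{1-z^2}\,|G_j'(z)|\le1,\qquad
\sqrt{1-z^2}\,G_j'(z)\to\sign z\quad\text{for }|z|<1 .
\end{equation}

\begin{lemma}\label{lem:production}
Let $u_0$ be as in~\eqref{eq:cone}. There exist $\lambda_j\in C^\infty(\S^2)$
and numbers $\gamma_j\to\gamma(\theta)$ such that
$|\nabla_\omega g_{\lambda_j}|\le1$ and
\[
\int_{\R^3}\Phi_{\lambda_j}(u_0):\nabla^2\zeta\d x
=-\gamma_j\int_{\R\tau}\zeta\d\H^1\qquad\text{for all }\zeta\in C_c^\infty(\R^3).
\]
\end{lemma}

\begin{proof}
The function $g_j(\omega):=G_j(\tau\cdot\omega)$ is even. It is therefore
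orthogonal to the kernel of $\Delta_\omega+2$, which consists of the linear
functions. Hence $g_j=g_{\lambda_j}$ for some smooth $\lambda_j$, and
$|\nabla_\omega g_j|\le1$ by~\eqref{eq:G}.

Let $\psi(r)$ be smooth and nondecreasing, equal to $0$ near $r=0$ and to
$\theta$ for $r\ge1$. Set
\[
v_\rho:=\cos\psi(r/\rho)\,\tau+\sigma\sin\psi(r/\rho)\,e .
\]
As $\rho\to0$, we have $v_\rho\to u_0$ and $\curl v_\rho\to0$ in
$L^1_{\rm loc}$. The field $D(v_\rho)$ is supported in $\{r\le\rho\}$. It equals
$\tau$ times the Jacobian of $v_\rho$ on a cross-section, and each cross-section
covers the cap $\{\tau\cdot\omega>\cos\theta\}$ once, with positive orientation.
Passing to the limit in~\eqref{eq:entropy}, we obtain the formula with
\[
\gamma_j=\int_{\{\tau\cdot\omega>\cos\theta\}}\tau\cdot\nabla_\omega g_j\d\omega
=2\pi\int_{\cos\theta}^1(1-z^2)\,G_j'(z)\d z .
\]
By~\eqref{eq:G}, this converges to $\gamma(\theta)$.
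\end{proof}

\begin{lemma}\label{lem:core}
Let $\tau,\theta,\sigma$ be as in~\eqref{eq:cone} and let $\rho>0$. For
$r\le\rho$, define
\begin{equation}\label{eq:profile}
v:=\cos\psi\,\tau+\sigma\sin\psi\,e,\qquad
\psi:=\big(\theta+\eps\log(r/\rho)\big)_+ .
\end{equation}
Per unit length of the axis, $v$ has energy $F_\eps$ at most
$\gamma(\theta)+C\eps^2$ and Dirichlet integral at most $C/\eps$.
\end{lemma}

\begin{proof}
Put $e':=\tau\times e$ and $n:=-\sin\psi\,\tau+\sigma\cos\psi\,e$. The field $v$
is constant where $\psi=0$. Elsewhere,
\[
\nabla v=\frac\eps r\,n\otimes e+\frac{\sigma\sin\psi}r\,e'\otimes e' .
\]
Hence $\curl v$ is parallel to $e'$, so the twist vanishes. Moreover,
\[
|\bb(v)|=\frac{\eps\sin\psi}r,\qquad
|A(v)|^2\le|\nabla v|^2=\frac{\eps^2+\sin^2\psi}{r^2}.
\]
The energy density is thus at most $\eps(\sin^2\psi+\eps^2/2)/r^2$. We integrate
against $2\pi r\d r$ and use $\mathrm d\psi=\eps\,\mathrm dr/r$.
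\end{proof}

\subsection{$\Gamma$-convergence analysis}
We will use the following density theorem~\cite[Theorem~2.56]{AFP}. If $\mu$ is
a Radon measure and $\limsup_{r\to0}\mu(B_r(x))/(2r)\ge t>0$ at every point of a
Borel set $S$, then $\mu(S)\ge t\,\H^1(S)$.

\begin{proof}[Proof of Theorem~\ref{th:Gamma}]
\step{1}{Compactness}
Suppose that $F_\eps(u_\eps)$ is bounded. By~\eqref{eq:beta}
and~\eqref{eq:basic}, $\curl u_\eps\to0$ in $L^2$. By Lemma~\ref{lem:D}(i) and
Theorem~\ref{th:compact}, a subsequence converges in $L^2$ to a curl-free unit
field $u$.

We may also assume that $|D(u_\eps)^\perp|\d x$ converges weakly$^*$ to a
measure $\mu$. Then $\mu(\Omega)\le\liminf F_\eps(u_\eps)$, and
\eqref{eq:entropy} yields
\[
\Big|\int\Phi_\lambda(u):\nabla^2\zeta\d x\Big|
\le\|\nabla_\omega g_\lambda\|_\infty\int|\zeta|\d\mu
\qquad\text{for }\zeta\in C_c^\infty(\Omega).
\]
Suppose that $u(x+r\,\cdot)\to u_0$ in $L^1(B_1)$ at some point $x\in\Omega$.
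Rescaling the test function, we obtain
\begin{equation}\label{eq:blowup}
\Big|\int\Phi_\lambda(u_0):\nabla^2\zeta\d y\Big|
\le\|\nabla_\omega g_\lambda\|_\infty\,\|\zeta\|_\infty\,
\liminf_{r\to0}\frac{\mu(B_r(x))}r
\end{equation}
for all $\zeta\in C_c^\infty(B_1)$.

\step{2}{Absence of walls}
At a point $x\in J_u$, the blow-up $u_0$ takes two distinct values
$u^\pm\in\S^2$ on the half-spaces $\{\pm\eta\cdot y>0\}$. Since $\curl u_0=0$,
the difference $u^+-u^-$ is parallel to $\eta$. Hence $\eta\cdot u^\pm=\pm z_0$
with $z_0\ne0$.

The odd polynomials $L(z^3)=z^3-3z^5$ and $L(z^5)=6z^5-10z^7$ do not both vanish
at $z_0$. Choose $\ell\in\{z^3,z^5\}$ with $L\ell(z_0)\ne0$, and take
$\lambda=\ell(\eta\cdot\omega)$. Then
\[
\int\Phi_\lambda(u_0):\nabla^2\zeta\d y
=-2L\ell(z_0)\int_{\{\eta\cdot y=0\}}\partial_\eta\zeta\d\H^2 .
\]
This is not bounded by a multiple of $\|\zeta\|_\infty$, so
\eqref{eq:blowup} forces $\mu(B_r(x))/r\to+\infty$. The density theorem gives
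$\H^1(J_u)=0$, and (i) is proved.

\step{3}{Lower bound}
To prove (ii), we may pass to a subsequence along which the lower limit is a
finite limit, and apply Step~1. Let $x\in S_u$. In~\eqref{eq:blowup} we take the
functions $\lambda_j$ of Lemma~\ref{lem:production}, and we let $\zeta$ increase
to the indicator function of $B_1$. As $j\to+\infty$, this gives
\[
\liminf_{r\to0}\frac{\mu(B_r(x))}{2r}\ge\gamma(\theta(x)).
\]
We apply the density theorem to the level sets of simple functions that increase
to $\gamma(\theta)$, and conclude that $\mu(\Omega)\ge F_0(u)$.

\step{4}{Upper bound away from $P$}
Let $u$ be a focal texture. With $N:=N_\eps$ as in~\eqref{eq:N}, we set
\[
\delta:=N^{-3},\qquad\Lambda:=\delta^{-M},\qquad\rho:=\delta^{M+1}.
\]
These parameters satisfy
\begin{equation}\label{eq:param}
\Lambda\rho\to0,\qquad N\Lambda^2\rho^2\to0,\qquad N\delta/\eps\to0,\qquad
\eps\log(1/\rho)\to0 .
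\end{equation}
We define a field $v$ outside $B_{2\delta}(P)$ by distinguishing three regions.

Where $\dist(\cdot,\Sigma)\ge2\rho$, we take $v:=u$. Here $\curl v=0$, so by
(T1) the energy is at most $C\eps\log(1/\rho)$. The remaining points lie in the
tube of (T2).

For $\rho\le r\le2\rho$, let $m:=\cos\theta\,\tau+\sigma\sin\theta\,e$ and
\[
v:=\frac{m+(r/\rho-1)w}{|m+(r/\rho-1)w|}.
\]
By (T2), $\nabla v=(\sigma\sin\theta/r)\,e'\otimes e'+O(\Lambda)$, where
$e'=\tau\times e$. The first term is symmetric, so $|\curl v|\le C\Lambda$ and
$|\nabla v|\le C/\rho$. The energy of this region is at most
$C\eps+CN\Lambda^2\rho^2$.

For $r\le\rho$, we define $v$ by~\eqref{eq:profile}, with $\tau=\tau(s)$ and
$\theta=\theta(s)$. Use tubular coordinates based on a parallel normal frame.
Then $\nabla v$ is the gradient computed in Lemma~\ref{lem:core} plus an error
$O(\Lambda)$, which comes from the derivative in $s$. The volume element differs
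from the straight one by a factor $1+O(\rho)$. The square root of the energy
density is a seminorm of $\nabla v$, and the energy of the error is at most
$CN\Lambda^2\rho^2$. Hence this region contributes at most
\[
\int_{\Sigma\cap\overline\Omega}\gamma(\theta)\d\H^1+o(1)=F_0(u)+o(1)
\]
to the energy in $\Omega$.

\step{5}{Upper bound near $P$}
Let $x_0\in P\cap\overline\Omega$. The length of $\Sigma\cap B_{4\delta}(x_0)$
is $O(\delta)$. Therefore, the estimates of Step~4 and Lemma~\ref{lem:core} give
\[
\int_{B_{3\delta}(x_0)\setminus B_{2\delta}(x_0)}|\nabla v|^2\d x
\le C\delta\Big(\frac1\eps+\log\frac1\rho\Big)\le\frac{C\delta}\eps .
\]
Choose $\delta'\in(2\delta,3\delta)$ such that the restriction of $v$ to
$\partial B_{\delta'}(x_0)$ is in $H^1$, with Dirichlet integral at most
$C/\eps$. Inside $B_{\delta'}(x_0)$, replace $v$ by the $0$-homogeneous
extension of this restriction. The extension has Dirichlet integral at most
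$C\delta/\eps$, and hence energy at most $CN\delta/\eps$.

Call $u_\eps\in H^1(\Omega;\S^2)$ the resulting field. It equals $u$ outside
$B_{3\delta}(\Sigma)$, so $u_\eps\to u$ in $L^2$. By~\eqref{eq:param},
$\limsup F_\eps(u_\eps)\le F_0(u)$. Together with (ii), this proves (iii).
\end{proof}

\section{Minimizers in a droplet}

In this section $\Omega$ is convex, with positive Gauss curvature. The inverse
of the Gauss map is $X(\omega)=p(\omega)\omega+\nabla_\omega p$. Let
$\zeta(x,\omega)$ be polynomial in $x$ and smooth in $\omega$, with
\begin{equation}\label{eq:admissible}
\omega\cdot\nabla_x\zeta=0,\qquad\int_{\S^2}\zeta(x,\omega)\d\omega=0 .
\end{equation}
Applying Lemma~\ref{lem:D}(iii) to each monomial in $x$, we obtain
\begin{equation}\label{eq:calibration}
\int_\Omega\nabla_x\zeta(x,u)\cdot D(u)^\perp\d x
=\int_{\S^2}\zeta(X(\omega),\omega)\d\omega\qquad\text{for all }u\in\mathcal A_\nu .
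\end{equation}

In the two lemmas that follow, we work under the assumptions of
Theorem~\ref{th:min}(ii). We write $r:=(x_1^2+x_2^2)^{1/2}$ and $e:=\nabla r$.
We extend $\bar u$ to $\R^3$ as the gradient of the signed distance from
$\partial\Omega$, which is the function
$\max_{\omega}(x\cdot\omega-p(\omega))$.

\begin{lemma}\label{lem:ubar}
The field $\bar u$ is a focal texture, with
$\Sigma=[Q'(-1),Q'(1)]\,e_3\subset\Omega$. It satisfies $e\cdot\bar u>0$ in
$\{r>0\}$, and
\begin{equation}\label{eq:F0}
F_0(\bar u)=\int_{\S^2}|Q'(\omega_3)-Q'(0)|\sqrt{1-\omega_3^2}\d\omega .
\end{equation}
\end{lemma}

\begin{proof}
At a maximum point $\omega$ of $x\cdot\omega-Q(\omega_3)$, the first- and
second-order conditions give
\[
x=Q'(\omega_3)e_3+t\omega,\qquad t\ge0 .
\]
If $r>0$, this means that $\omega=\cos\psi\,e_3+\sin\psi\,e$, where
$\psi\in(0,\pi)$ solves
\begin{equation}\label{eq:psi}
x_3=Q'(\cos\psi)+r\cot\psi .
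\end{equation}
The solution is unique, because the right-hand side is strictly decreasing. On
the axis and outside $\Sigma$, we have $\omega=\pm e_3$. The map
$(t,\omega)\mapsto x$ has Jacobian $t\,(t+Q''(\omega_3)(1-\omega_3^2))$, which
is positive for $t>0$. Hence $\bar u=\omega$ is smooth outside $\Sigma$. The
eigenvalues of $\nabla\bar u$ are at most $1/t\le1/\dist(x,\Sigma)$. Since the
signed distance is smooth outside $\Omega$, the segment $\Sigma$ lies in
$\Omega$. This proves (T1).

Let $P$ consist of the points $Q'(z)e_3$ such that $z\in\{0,\pm1\}$ or
$Q''(z)=0$. This set is finite. On $\Sigma\setminus P$, define $\psi_0$ by
$x_3=Q'(\cos\psi_0(x_3))$. The zeros of $Q''$ have finite order, so $|\psi_0'|$
and $1/\sin\psi_0$ are bounded by a negative power of the distance from $P$.
Equation~\eqref{eq:psi} reads $\psi=\psi_0(x_3-r\cot\psi)$. By the contraction
principle, there is $M'$ such that
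\[
\frac{|\psi-\psi_0(x_3)|}r+|\nabla\psi|\le\delta^{-M'}
\]
whenever $x_3e_3\in\Sigma\setminus B_\delta(P)$ and $r\le\delta^{M'}$. This gives
(T2), with $\sigma=1$, $\tau=\pm e_3$ and $\theta=\min(\psi_0,\pi-\psi_0)$.

Finally, for $x_3>Q'(0)$, the number $\gamma(\theta(x_3))$ is the integral of
$\sqrt{1-\omega_3^2}$ over the cap $\{Q'(\omega_3)>x_3\}$. The case $x_3<Q'(0)$
is analogous, and \eqref{eq:F0} follows from Fubini's theorem.
\end{proof}

The next lemma shows that a field with no entropy production off the axis is
determined by its values outside the droplet.

\begin{lemma}\label{lem:unique}
Let $u\colon\R^3\to\S^2$ be measurable and equal to $\bar u$ outside $\Omega$.
If $\Div\Div\Phi_\lambda(u)=0$ in $\{r>0\}$ for every
$\lambda\in C^\infty(\S^2)$, then $u=\bar u$ almost everywhere.
\end{lemma}

\begin{proof}
For $r>0$, set $z:=\omega\cdot\bar u(x)$ and
\[
\Theta(x,\omega):=(1-z)(3+z),\qquad\lambda:=\Theta^2,\qquad
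\Phi(x,\omega):=\Phi_{\lambda(x,\cdot)}(\omega).
\]
Fix $\delta>0$. The estimates below hold for
$x\in\overline\Omega\cap\{r\ge\delta\}$, with constants that depend on $\delta$.

\step{1}{Positivity}
Substituting $\lambda=\Theta^2$ in~\eqref{eq:Phi}, we find
\[
\xi\cdot\Phi\xi=\Theta\,(\Theta+\Delta_\omega\Theta)\,(\xi\cdot\omega)^2
+\big|\Theta\,\xi^\perp-(\xi\cdot\omega)\nabla_\omega\Theta\big|^2
\]
for all $\xi\in\R^3$. Moreover,
\[
\Theta\ge|\omega-\bar u|^2,\qquad
\Theta+\Delta_\omega\Theta=1+2z+5z^2\ge\tfrac45 .
\]
Hence $\Phi$ is positive definite when $\omega\ne\bar u(x)$. Now $e\cdot\bar u$
is bounded below by a positive constant. Using the first term for $\omega$ near
$\bar u(x)$, and compactness for the other values of $\omega$, we obtain
\begin{equation}\label{eq:positive}
e\cdot\Phi e\ge c\,|\omega-\bar u|^2 .
\end{equation}

\step{2}{Lower-order terms}
The function $\lambda$ vanishes to fourth order on the graph
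$\{\omega=\bar u(x)\}$. Each derivative lowers this order by at most one. The
operator $T:=\omega\cdot\nabla_x$ does not lower it, because
$(\nabla\bar u)\bar u=0$ and so $T(\omega-\bar u)=-\nabla\bar u\,(\omega-\bar u)$.
We have
\begin{align*}
\Div_x\Phi&=\nabla_x\lambda-\tfrac12\,\omega\Div_x\nabla_\omega\lambda
-\tfrac12T\nabla_\omega\lambda+\tfrac12\,\omega\,T\Delta_\omega\lambda,\\
\Div_x\Div_x\Phi&=\Delta_x\lambda-T\Div_x\nabla_\omega\lambda
+\tfrac12T^2\Delta_\omega\lambda .
\end{align*}
Therefore $\Phi$, $\Div_x\Phi$ and $\Div_x\Div_x\Phi$ vanish to second order on
the graph, and
\begin{equation}\label{eq:lower}
|\Phi|+|\Div_x\Phi|+|\Div_x\Div_x\Phi|\le C|\omega-\bar u|^2 .
\end{equation}

\step{3}{Conclusion}
The function $\lambda$ is a polynomial in $\omega$ whose coefficients are smooth
in $x$. Applying the hypothesis to each monomial, we obtain
\[
\int\big[\Div_x\Div_x(\phi\,\Phi)\big](x,u(x))\d x=0
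\qquad\text{for all }\phi\in C^2_c(\{r>0\}).
\]
The integrand vanishes outside $\Omega$, where $u=\bar u$. We may thus choose
$\phi(r)=(r-\delta)_+^3\exp(\kappa r)$ near $\overline\Omega$, with $\kappa>0$.
By~\eqref{eq:positive} and~\eqref{eq:lower},
\[
\int_\Omega(c\,\phi''-C\phi'-C\phi)\,|u-\bar u|^2\d x\le0 .
\]
Since $\phi''\ge\kappa\phi'\ge\kappa^2\phi$, the weight is positive in
$\{r>\delta\}$ when $\kappa$ is large. Hence $u=\bar u$ there. As $\delta$ is
arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:min}]
\step{1}{Proof of (i)}
Let $f$ be a smooth tangent field on $\S^2$ with $|f|\le1$ and
$\int_{\S^2}f=0$. The function $\zeta=x\cdot f(\omega)$
satisfies~\eqref{eq:admissible}. By~\eqref{eq:calibration} and
Lemma~\ref{lem:D}(i),
\[
F_\eps(u^*_\eps)\ge\int_{\S^2}f\cdot\nabla_\omega p\d\omega .
\]
The inequality extends to measurable $f$ by approximation. (The mean can be
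corrected by subtracting a small field of the form $x_0^\perp$.) The condition
$\int f=0$ says that $f$ is orthogonal to all the fields
$x_0^\perp=\nabla_\omega(x_0\cdot\omega)$. By the Hahn--Banach theorem, the
supremum over $f$ is the $L^1$-distance of $\nabla_\omega p$ from these fields.
It vanishes only if $p$ is affine, that is, if $\Omega$ is a ball.

\step{2}{The minimal energy}
From now on we assume the hypotheses of (ii). By Lemma~\ref{lem:ubar} and
Theorem~\ref{th:Gamma}(iii),
\begin{equation}\label{eq:upper}
\limsup_{\eps\to0}F_\eps(u_\eps^*)\le F_0(\bar u).
\end{equation}
Extend $u_\eps^*$ by $\bar u$ outside $\Omega$, where its curl and $D^\perp$
then vanish. Let $\mm_\eps$ be the push-forward of $D(u^*_\eps)^\perp\d x$ under
$x\mapsto(x,u_\eps^*(x))$. It is a vector measure on
$\overline\Omega\times\S^2$, of mass at most $F_\eps(u^*_\eps)$.

Any sequence $\eps\to0$ has a subsequence along which $F_\eps(u_\eps^*)$
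converges, $u_\eps^*\to u$ in $L^2_{\rm loc}(\R^3)$, and
$\mm_\eps\to\mm$ weakly$^*$. By~\eqref{eq:calibration},
\begin{equation}\label{eq:calm}
\int\nabla_x\zeta\cdot\mathrm d\mm=\int_{\S^2}\zeta(X(\omega),\omega)\d\omega
\end{equation}
for every $\zeta$ as in~\eqref{eq:admissible}. Note that the second condition
in~\eqref{eq:admissible} holds whenever $\zeta$ is odd in $\omega$.

Take $\zeta=G_j'(\omega_3)\,x\cdot e_3^\perp$, with $G_j$ as in~\eqref{eq:G}.
As $j\to+\infty$, the gradient $\nabla_x\zeta$ converges boundedly, at every
point, to
\[
f_0:=\sign(\omega_3)\,\frac{e_3^\perp}{|e_3^\perp|},
\]
where $f_0:=0$ at the poles and on the equator. Since
$X\cdot e_3^\perp=Q'(\omega_3)(1-\omega_3^2)$ and $Q'$ is increasing, the
right-hand side of~\eqref{eq:calm} converges to~\eqref{eq:F0}. Hence
\[
F_0(\bar u)=\int f_0\cdot\mathrm d\mm\le|\mm|(\overline\Omega\times\S^2)
\le\lim_{\eps\to0}F_\eps(u^*_\eps).
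\]
By~\eqref{eq:upper}, equality holds throughout. This proves the convergence of
the energies. It also shows that $\mm=f_0|\mm|$ and that $|\mm|$ is concentrated
on $\{0<|\omega_3|<1\}$.

\step{3}{The measure $\mm$ is carried by the axis}
Set
\[
I:=x_1\omega_1+x_2\omega_2,\qquad J:=x_1\omega_2-x_2\omega_1,
\]
so that $I^2+J^2=r^2(1-\omega_3^2)$. The vector $\nabla_xJ=\omega\times e_3$ is
orthogonal to $\omega$ and to $f_0$. Moreover, $J(X(\omega),\omega)=0$, because
$X(\omega)$ lies in the span of $e_3$ and $\omega$. We may therefore take
$\zeta=\omega_3J^2\,x\cdot e_3^\perp$ in~\eqref{eq:calm}, and we obtain
\[
\int|\omega_3|\sqrt{1-\omega_3^2}\;J^2\d|\mm|=0 .
\]
Thus $J=0$ almost everywhere with respect to $|\mm|$.

Next, $\curl u^*_\eps\to0$ in $L^2(\R^3)$. By Lemma~\ref{lem:D}(ii), applied to
each monomial in $x$ multiplied by a cut-off function,
\[
\int(\omega\times\nabla_\omega q)\cdot\mathrm d\mm=0
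\]
for every polynomial $q(x,\omega)$. We choose $q=\omega_3IJ$, for which
\[
(\omega\times\nabla_\omega q)\cdot e_3^\perp
=(e_3\times\omega)\cdot\nabla_\omega q=\omega_3(I^2-J^2).
\]
Since $\mm=f_0|\mm|$ and $J=0$, it follows that
\[
\int|\omega_3|\sqrt{1-\omega_3^2}\;r^2\d|\mm|=0 .
\]
Hence $\mm$ is concentrated on $\{r=0\}$.

\step{4}{Conclusion}
We pass to the limit in~\eqref{eq:entropy}. For any $\lambda\in C^\infty(\S^2)$
and $\phi\in C_c^\infty(\{r>0\})$,
\[
\int\Phi_\lambda(u):\nabla^2\phi\d x
=-\int\phi(x)\,\nabla_\omega g_\lambda(\omega)\cdot\mathrm d\mm=0 .
\]
Lemma~\ref{lem:unique} gives $u=\bar u$. The limit does not depend on the
subsequence, so $u^*_\eps\to\bar u$ in $L^2(\Omega)$.
\end{proof}

\end{document}
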